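\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\leB}{\leq_{\rm B}}
\newcommand{\lB}{<_{\rm B}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Equivalence relations between $E_0$ and $E_2$]{Borel equivalence relations between $E_0$ and $E_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We assign sets of digits to the points of a profinite completion of the free group, in such a way that two points lie in the same coset of the free group exactly when their digits agree modulo a summable ideal. This yields a countable Borel equivalence relation $E$ such that
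\begin{enumerate}
\item[---] $E$ is Borel reducible to the summable equivalence relation $E_2$ but
\item[---] $E$ is not hyperfinite.
\end{enumerate}
So $E_2$ is not an immediate successor of $E_0$, which settles the question left open by Hjorth's dichotomy for $E_2$. We show further that the inclusion order on Borel sets embeds into Borel reducibility between $E_0$ and $E_2$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

\subsection{The context and the main results}
This paper brings digit expansions to bear on a problem about Borel reducibility. Hu and Solecki \cite{HS}, extending \cite{So}, defined subgroups of $\mathbb R$ by requiring that the set of places where the digits of a number change belong to a given analytic P-ideal. With summable ideals, they obtained many Polish $\mathbb Q$-vector spaces between the least uncountable one and $\mathbb R$. We give a construction over a free group that resembles theirs. It produces many Borel equivalence relations between $E_0$ and $E_2$, where, to our knowledge, none had been found.

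The simplest instance of the construction can be described with no terminology from the theory of reducibility.

\smallskip

\noindent {\em There are a compact family $C$ of subsets of $\N$ and a free continuous action of the free group of rank two on $C$, preserving a Borel probability measure, such that $x,y\in C$ lie in the same orbit if and only if $\sum_{n\in x\sd y} 1/n<\infty$.}

\smallskip

We turn to the definitions. Let $E$ and $E'$ be Borel equivalence relations on standard Borel spaces $X$ and $X'$. A {\bf reduction} of $E$ to $E'$ is a map $f\colon X\to X'$ such that $xEy\Leftrightarrow f(x)E'f(y)$. We write
\[
E\leB E'
\]
if there is a Borel reduction, and $E\lB E'$ if, in addition, $E'\not\leB E$. The relation $E$ is {\bf countable} if its classes are countable, and {\bf smooth} if it is Borel reducible to equality on $\mathbb R$. For $x,y\subseteq\N$, let
\[
xE_0y\Leftrightarrow x\sd y\hbox{ is finite},\qquad xE_2y\Leftrightarrow \sum_{n\in x\sd y}\frac1n<\infty.
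\]
A countable Borel $E$ is {\bf hyperfinite} precisely when $E\leB E_0$. On sequences of subsets of $\N$, one also has $E_1$, which is eventual equality, and $E_3$, which is $E_0$ in each coordinate.

By the theorem of Harrington, Kechris, and Louveau \cite{HKL}, $E_0\leB E$ for each non-smooth Borel $E$. Kechris and Louveau \cite{KL}, for $i=1$, and Hjorth and Kechris \cite{HK2}, for $i=3$, showed that

\smallskip
\noindent {\em if $E\leB E_i$, then $E_i\leB E$ or $E\leB E_0$.}
\smallskip

\noindent For $E_2$, Hjorth \cite{Hj} obtained a weaker conclusion:

\smallskip
\noindent {\em if $E\leB E_2$, then $E_2\leB E$ or $E$ is Borel reducible to a countable Borel equivalence relation.}
\smallskip

\noindent It remained open whether the second alternative can be improved to $E\leB E_0$; see \cite{HK1} and \cite[Chapter~15]{Ka}. Equivalently, the question is whether some Borel equivalence relation $E$ satisfies
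\begin{equation}\label{E:que}
E_0\lB E\lB E_2.
\end{equation}

The closest results that we know of concern actions of abelian Polish groups, one of which induces $E_2$. Ding and Gao \cite{DG} proved that a countable Borel equivalence relation reducible to an action of a non-Archimedean abelian Polish group is hyperfinite. Allison \cite{Al} proved that every treeable countable Borel equivalence relation is reducible to an action of some abelian Polish group. His theorem does not decide \eqref{E:que}, and it becomes false if the target is required to be $E_2$; see Proposition~\ref{P:shift}.

We show that \eqref{E:que} has a solution, and that the solutions form a complicated partial order.

\begin{theorem}\label{T:main}
To each non-empty Borel set $U\subseteq 2^\N$, one can assign a countable Borel equivalence relation $R_U$ so that, for all such sets $U$ and $V$,
\begin{enumerate}
\item[(i)] $E_0\leB R_U\leB E_2$;
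\item[(ii)] if $U\subseteq V$, then $R_U\leB R_V$;
\item[(iii)] if $U\not\subseteq V$, then $R_U\not\leB R_V$.
\end{enumerate}
\end{theorem}

Suppose that both $U$ and its complement $V$ are non-empty. By (i), the inequality $R_U\leB E_0$ would give $R_U\leB R_V$, and $E_2\leB R_U$ would give $R_V\leB R_U$. Both are excluded by (iii). Thus $E=R_U$ satisfies \eqref{E:que}.

Adams and Kechris \cite{AK} proved the statement of Theorem~\ref{T:main} without the upper bound $E_2$. With the upper bound, we get the following counterpart of \cite[Theorem~1.1]{HS}.

\begin{corollary}\label{C:fin}
There are countable Borel equivalence relations $R^x$, for $x\subseteq\N$, all satisfying \eqref{E:que}, such that $R^x\leB R^y$ if and only if $x\setminus y$ is finite.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{C:fin} from Theorem~\ref{T:main}]
Let $U_x$ consist of all $z\subseteq\N$ for which $z\setminus\{2n\mid n\in x\}$ is finite. This set is Borel, non-empty, and has non-empty complement. Also, $U_x\subseteq U_y$ exactly when $x\setminus y$ is finite. Put $R^x=R_{U_x}$.
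\end{proof}

We comment on the ingredients. The scheme resembles that of \cite{HS}: attach to a group element $z$ a set $j(z)$, control $j$ under the group operation, and measure the distance between two elements by a submeasure of $j$ of their difference. The sets $j(z)$ that we use come from iterated $\Z/2$-homology covers. Arzhantseva, Guentner, and \v{S}pakula \cite{AGS} used these covers to embed a box space of the free group coarsely into Hilbert space, and Lemma~\ref{L:dig} is a form of their comparison of the wall metric with the word metric. The non-reducibility proof adapts boundary arguments for commuting groups due to Adams \cite{Ad}, Hjorth and Kechris \cite{HK3}, and Ozawa \cite{Oz}; see also \cite{MS}. The passage from an antichain of ergodic relations to all Borel sets follows \cite{AK}.

Section~\ref{S:2} contains the construction. A single solution to \eqref{E:que} is obtained in Theorem~\ref{T:one}, and a relation for each set of primes in Theorem~\ref{T:con}. Section~\ref{S:3} shows, in Theorem~\ref{T:rig}, that a reduction between two of these relations forces an inclusion between the sets of primes. Theorem~\ref{T:main} is deduced in Section~\ref{S:4}.

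\subsection{Conventions}
We let $\N=\{1,2,\dots\}$ and identify subsets of $\N$ with points of $2^\N$. The cyclic group of order $p$ is $\Z/p$. Throughout, $F$ is the free group with generators $a,b$, and $|w|$ is the length of the reduced word $w\in F$. Graphs may have loops and parallel edges. A loop is a cycle of length one and contributes two to the degree, and two parallel edges form a cycle of length two. The total variation norm of a measure is denoted by $\|\cdot\|$.

\section{A class of countable equivalence relations}\label{S:2}

In Section~\ref{Su:test}, we record a way of recognizing relations reducible to $E_2$. Digits are introduced in Section~\ref{Su:dig} and are applied to the cosets of $F$ in Section~\ref{Su:cos}. The general construction is in Section~\ref{Su:pri}.

\subsection{Tests and the summable ideal}\label{Su:test}

A {\bf test} on a standard Borel space is a Borel function with finitely many values.

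\begin{lemma}\label{L:test}
Let $(g_i)$ be a countable family of tests on $X$, and let $c_i>0$ be real numbers, called weights. Put
\[
\rho(x,y)=\sum_{i\colon g_i(x)\neq g_i(y)}c_i.
\]
Then the equivalence relation $\rho(x,y)<\infty$ is Borel reducible to $E_2$. If $X$ is a Polish space and the tests are continuous and separate points, then the reduction can be taken continuous and injective.
\end{lemma}

\begin{proof}
The harmonic series diverges and its terms tend to $0$. So there are pairwise disjoint finite sets $P_{i,v}\subseteq\N$, for $v$ in the range of $g_i$, with $c_i\leq\sum_{n\in P_{i,v}}1/n\leq 2c_i$. Let $\theta(x)=\bigcup_iP_{i,g_i(x)}$. Then
\[
2\rho(x,y)\leq\sum_{n\in\theta(x)\sd\theta(y)}\frac1n\leq4\rho(x,y),
\]
and $\theta$ is as required.
\end{proof}

\subsection{Digits over the free group}\label{Su:dig}

We define normal subgroups $F=N_0\supseteq N_1\supseteq\cdots$ of finite index in $F$. They play the role of the base sequence in \cite{HS}.

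Given $N_n$, let $G_n=F/N_n$. The Cayley graph of $G_n$ has the set of edges
\[
D_n=G_n\times\{a,b\},
\]
where $(g,s)$ joins $g$ to $gs$. The group $G_n$, and hence $F$, acts on $D_n$ by left multiplication. A word $w$ determines a walk in this graph starting at $1$. Let
\[
j_n(w)=\{e\in D_n\mid\hbox{the walk crosses $e$ an odd number of times}\},
\]
where crossings in both directions are counted. Cancellation in $w$ does not affect this set, and concatenation of walks gives
\begin{equation}\label{E:coc}
j_n(vw)=j_n(v)\sd v\,j_n(w).
\end{equation}
So $w\mapsto(j_n(w),wN_n)$ is a homomorphism from $F$ to the finite group $(\Z/2)^{D_n}\rtimes G_n$. We let $N_{n+1}$ be its kernel.

The set of vertices of odd degree in $j_n(w)$ is $\{1\}\sd\{wN_n\}$. In particular, $j_n(w)$ determines $wN_n$. Therefore,
\begin{equation}\label{E:det}
j_n(v)=j_n(w)\Leftrightarrow vN_{n+1}=wN_{n+1}.
\end{equation}

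Let
\[
K=\varprojlim G_n.
\]
This is a compact metrizable group, and we denote its Haar probability measure by $\mu$. Since $j_n$ factors through $G_{n+1}$, it defines a continuous function on $K$, which still satisfies \eqref{E:coc}. By \eqref{E:det}, the functions $j_n$ separate the points of $K$. We call $j_n(z)$ the set of {\bf digits of $z$ at level $n$}.

To see the relation with \cite{HS}, run the same definition with $\Z$ in place of $F$. Then $N_n=2^n\Z$, the group $K$ consists of the $2$-adic integers, and $|j_n(z)|$ is the distance from $z$ to $0$ in the cycle $\Z/2^{n+1}$. For $n\geq 1$, the number $2^{-n}|j_n(z)|$ is at least $1/2$ if the binary digits of $z$ at the places $n-1$ and $n$ differ, and at most $1/2$ if they agree. So, in rank one, the sizes of the sets $j_n(z)$ register the changes of digits of $z$.

\begin{lemma}\label{L:dig}
Let $n\geq0$ and $z\in K$.
\begin{enumerate}
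\item[(i)] Each $w\in N_n\setminus\{1\}$ has $|w|\geq2^n$, and each cycle in the Cayley graph of $G_n$ has at least $2^n$ edges.
\item[(ii)] If $|j_n(z)|<2^n$, then there is $w\in F$ with $j_n(w)=j_n(z)$ and $|w|=|j_n(z)|$.
\item[(iii)] $|j_n(z)|\leq|j_{n+1}(z)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The label of a cycle is a non-trivial reduced word in $N_n$, so the second assertion follows from the first. We prove the first by induction, the case $n=0$ being clear. Let $w\in N_{n+1}$ be a non-trivial reduced word. Its walk in the Cayley graph of $G_n$ is closed and does not backtrack. Hence the edges it uses contain a cycle, which has at least $2^n$ edges. Since $j_n(w)=\emptyset$, each of these edges is crossed at least twice. Thus $|w|\geq2^{n+1}$.

(ii) By (i), the set $j_n(z)$ is a forest. If it is empty, take $w=1$. Otherwise, it has exactly two vertices of odd degree, one of which is $1$. A finite tree with an edge has at least two leaves, so $j_n(z)$ is a single tree with exactly two leaves. That is, it is a simple path starting at $1$. Let $w$ be its label.

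(iii) We can assume that $z$ is represented by a word. Its walk in $G_{n+1}$ projects onto its walk in $G_n$. An edge of $D_n$ crossed an odd number of times has a preimage in $D_{n+1}$ crossed an odd number of times.
\end{proof}

By Lemma~\ref{L:dig}(i), the natural map $F\to K$ is injective. From now on, $F$ is viewed as a dense subgroup of $K$.

\subsection{The cosets of $F$}\label{Su:cos}

For $x,y\in K$, let
\[
d_n(x,y)=|j_n(x)\sd j_n(y)|=|j_n(x^{-1}y)|.
\]
The two expressions agree by \eqref{E:coc}. Each $d_n$ is a pseudometric, and
\begin{equation}\label{E:dn}
d_n\leq d_{n+1}\quad\hbox{and}\quad d_n(x,xw)\leq|w|\ \hbox{ for }w\in F.
\end{equation}
So $d_n(x,y)$ is bounded in $n$ if $xF=yF$. The first part of the next lemma says that otherwise it is exponentially large for infinitely many $n$.

\begin{lemma}\label{L:gap}
\begin{enumerate}
\item[(i)] If $d_n(x,y)<2^{n-1}$ for all $n\geq m$, then $y=xw$ for some $w\in F$ with $|w|=d_m(x,y)$.
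\item[(ii)] For $n\geq1$, we have $(\mu\times\mu)\big(\{(x,y)\mid d_n(x,y)<2^{n-1}\}\big)\leq6\cdot3^{-2^{n-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $z=x^{-1}y$. For $n\geq m$, Lemma~\ref{L:dig}(ii) and \eqref{E:det} give $w_n\in F$ that has length $d_n(x,y)$ and the same image in $G_{n+1}$ as $z$. Then $w_n^{-1}w_{n+1}\in N_{n+1}$ and
\[
|w_n^{-1}w_{n+1}|<2^{n-1}+2^n<2^{n+1}.
\]
By Lemma~\ref{L:dig}(i), $w_{n+1}=w_n$. Hence $z=w_m$.

(ii) The number of words of length at most $r$ lies between $3^r$ and $2\cdot3^r$. By Lemma~\ref{L:dig}(i), words of length less than $2^n$ have distinct images in $G_{n+1}$, so $|G_{n+1}|\geq3^{2^n-1}$. By Lemma~\ref{L:dig}(ii), the condition $d_n(x,y)<2^{n-1}$ confines the image of $x^{-1}y$ in $G_{n+1}$ to a set with at most $2\cdot3^{2^{n-1}}$ elements. This image is uniformly distributed, and the estimate follows.
\end{proof}

Let $j(z)$ be the subset $\bigsqcup_nj_n(z)$ of $\bigsqcup_nD_n$. Consider the summable ideal
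\[
I=\Big\{A\subseteq\bigsqcup_nD_n\ \Big|\ \sum_n2^{-n}|A\cap D_n|<\infty\Big\}.
\]

\begin{theorem}\label{T:one}
We have $F=\{z\in K\mid j(z)\in I\}$ and, for $x,y\in K$,
\begin{equation}\label{E:cos}
xF=yF\Leftrightarrow j(x)\sd j(y)\in I.
\end{equation}
The relation $xF=yF$ has a continuous injective reduction to $E_2$ and satisfies \eqref{E:que}.
\end{theorem}

\begin{proof}
The right-hand side of \eqref{E:cos} says that $\sum_n2^{-n}d_n(x,y)<\infty$. It follows from $xF=yF$ by \eqref{E:dn}. Conversely, it implies that $d_n(x,y)<2^{n-1}$ for large $n$, so $xF=yF$ by Lemma~\ref{L:gap}(i). The formula for $F$ is the case $x=1$. To get the reduction, apply Lemma~\ref{L:test} to the tests ``$e\in j_n(x)$,'' for $n\geq 0$ and $e\in D_n$, with weights $2^{-n}$.

The relation is induced by the right translation action of $F$ on $K$. This action is free and preserves the non-atomic measure $\mu$. It is ergodic since $F$ is dense. So the relation is not smooth, and $E_0$ reduces to it by \cite{HKL}. A countable group with a free, probability measure preserving action whose orbit relation is hyperfinite is amenable \cite{JKL}. Hence our relation does not reduce to $E_0$. Finally, $E_2$ does not reduce to any countable Borel equivalence relation; see \cite{HK1} or \cite{Ka}.
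\end{proof}

The statement at the beginning of the introduction follows by taking for $C$ the image of $K$ under the reduction.

\subsection{The relation associated with a set of primes}\label{Su:pri}

\subsubsection{The action}
For a prime $p$, let $W_p=F^{\Z/p}\rtimes\Z/p$, with multiplication
\[
(u,r)(v,s)=\big((u_kv_{k-r})_{k\in\Z/p},\,r+s\big).
\]
It acts on $K^{\Z/p}$ by
\[
\big((u,r)x\big)_k=x_{k-r}u_k^{-1}.
\]
For a set $S$ of primes, let
\[
\Gamma_S=\bigoplus_{p\in S}W_p,\qquad\Delta_S=\bigoplus_{p\in S}F^{\Z/p},\qquad K_S=\prod_{p\in S}K^{\Z/p},
\]
where $\bigoplus$ denotes the group of finitely supported sequences. The coordinatewise action of $\Gamma_S$ on $K_S$ preserves the Haar probability measure $\mu_S$. The normal subgroup $\Delta_S$ of $\Gamma_S$ acts ergodically, since it is dense in $K_S$ and acts by translations.

A pair $(p,n)$ is {\bf admissible} if $p\in S$ and $n\geq p$. A point $x\in K_S$ is {\bf separated at} $(p,n)$ if
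\[
d_n(x_{p,k},x_{p,l})\geq2^{n-1}\ \hbox{ for all distinct }k,l\in\Z/p.
\]
Let $X_S$ be the set of all $x\in K_S$ such that each point of the orbit of $x$ is separated at all but finitely many admissible pairs. Let
\[
Q_S
\]
be the orbit equivalence relation of $\Gamma_S$ on $X_S$.

\begin{lemma}\label{L:free}
The set $X_S$ is Borel, invariant, and conull, and $\Gamma_S$ acts freely on it.
\end{lemma}

\begin{proof}
The first two properties are clear. By Lemma~\ref{L:gap}(ii), the probabilities of not being separated at $(p,n)$, summed over all admissible pairs, total at most $\sum_n6n^3\,3^{-2^{n-1}}<\infty$. As $\Gamma_S$ is countable, the Borel--Cantelli lemma shows that $X_S$ is conull.

If $x\in X_S$ and $p\in S$, then the cosets $x_{p,k}F$, for $k\in\Z/p$, are distinct by \eqref{E:dn}. So an element $(u,r)\in W_p$ fixing $x_p$ has $r=0$, and then $u$ is trivial.
\end{proof}

\subsubsection{Tests invariant under rotations}
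A rotation of the coordinates changes too many digits for the tests of Theorem~\ref{T:one} to be of use. We replace them with tests that inspect a random sample of digits up to rotation.

For $x,y\in K^{\Z/p}$, $r\in\Z/p$, and $n\geq1$, put
\[
d_n^r(x,y)=\max_kd_n(x_k,y_{k+r}),\qquad d_n^*(x,y)=\min_rd_n^r(x,y).
\]
For $A\subseteq D_n$, let $g_{n,A}(x)$ be the orbit of the tuple $(j_n(x_k)\cap A)_{k\in\Z/p}$ under cyclic shifts. Choose $A$ at random, including each edge independently with probability $2^{-n/2}$. Let $\pi_n(x,y)$ be the probability that $g_{n,A}(x)\neq g_{n,A}(y)$.

\begin{lemma}\label{L:samp}
For $x,y\in K^{\Z/p}$ and $n\geq1$,
\[
1-p\exp\big(-2^{-n/2}d_n^*(x,y)\big)\leq\pi_n(x,y)\leq p\,2^{-n/2}d_n^*(x,y).
\]
\end{lemma}

\begin{proof}
Let $B_r=\bigcup_k\big(j_n(x_k)\sd j_n(y_{k+r})\big)$. Then $d_n^r(x,y)\leq|B_r|\leq p\,d_n^r(x,y)$, and $g_{n,A}(x)=g_{n,A}(y)$ if and only if $A$ is disjoint from some $B_r$. For a fixed $r$, the set $A$ meets $B_r$ with probability at most $2^{-n/2}|B_r|$, which gives the upper bound. It misses $B_r$ with probability at most $\exp(-2^{-n/2}|B_r|)$. Summing over $r$ gives the lower bound.
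\end{proof}

\subsubsection{The reduction}
We treat all sets $S$ at once. View $K_S$ as a subgroup of $\prod_pK^{\Z/p}$, the product over all primes, by making the coordinates outside $S$ trivial. Then
\[
{\mathcal X}=\{(S,x)\mid S\hbox{ a set of primes and }x\in X_S\}
\]
is a Borel subset of a compact metrizable space. Define a countable Borel equivalence relation $Q$ on $\mathcal X$ by
\[
(S,x)\,Q\,(T,y)\Leftrightarrow S=T\hbox{ and }x\,Q_S\,y.
\]

\begin{theorem}\label{T:con}
$Q\leB E_2$.
\end{theorem}

\begin{proof}
For each prime $p$, we use the following tests of $(S,x)\in\mathcal X$:
\begin{enumerate}
\item[---] countably infinitely many copies of the test ``$p\in S$,'' each of weight $1$;
\item[---] the tuple $(j_p(x_{p,k}))_{k\in\Z/p}$, of weight $1$;
\item[---] $g_{n,A}(x_p)$, for $n\geq p$ and $A\subseteq D_n$, weighted by the probability of $A$.
\end{enumerate}
Let $\rho$ be as in Lemma~\ref{L:test}. Points with distinct first coordinates are at infinite $\rho$-distance. For $x,y\in X_S$, the distance between $(S,x)$ and $(S,y)$ is
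\begin{equation}\label{E:rho}
\big|\{p\in S\mid d_p^0(x_p,y_p)\neq0\}\big|+\sum_{(p,n)\text{ admissible}}\pi_n(x_p,y_p).
\end{equation}
We need to see that \eqref{E:rho} is finite if and only if $x\,Q_S\,y$.

Assume that $x\,Q_S\,y$. Then $x_p=y_p$ for all but finitely many $p$. For each remaining $p$, the sequence $d_n^*(x_p,y_p)$ is bounded by \eqref{E:dn}. So \eqref{E:rho} is finite by the upper bound in Lemma~\ref{L:samp}.

Assume now that \eqref{E:rho} is finite. Call an admissible pair $(p,n)$ good if $y$ is separated at $(p,n)$ and there is $r(p,n)\in\Z/p$ with
\[
d_n^{r(p,n)}(x_p,y_p)<2^{n-3}.
\]
If there is no such $r(p,n)$, then Lemma~\ref{L:samp} and $p\leq n$ give
\[
\pi_n(x_p,y_p)\geq1-n\exp(-2^{n/2-3}),
\]
and the right-hand side tends to $1$ as $n\to\infty$. Since each $n$ occurs in only finitely many admissible pairs, and since $y\in X_S$, all but finitely many admissible pairs are good.

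For a good pair $(p,n)$ and $r\in\Z/p$, we have
\begin{equation}\label{E:uni}
d_n^r(x_p,y_p)<2^{n-2}\Rightarrow r=r(p,n).
\end{equation}
Indeed, the triangle inequality through $x_{p,0}$ gives $d_n(y_{p,r},y_{p,r(p,n)})<2^{n-1}$, and $y$ is separated at $(p,n)$. If $(p,n+1)$ is also good, then $d_n\leq d_{n+1}$ shows that \eqref{E:uni} applies to $r=r(p,n+1)$. So $r(p,n+1)=r(p,n)$.

It follows that, for each $p\in S$, the sequence $r(p,n)$ is eventually equal to some $r$. By Lemma~\ref{L:gap}(i), $y_{p,k+r}\in x_{p,k}F$ for all $k$. Thus $y_p\in W_px_p$.

Moreover, for all but finitely many $p\in S$, all pairs $(p,n)$ with $n\geq p$ are good and $d_p^0(x_p,y_p)=0$. For such $p$, \eqref{E:uni} gives $r(p,p)=0$, so $r(p,n)=0$ for all $n\geq p$. Lemma~\ref{L:gap}(i) with $m=p$ then yields $y_p=x_p$. Hence $y\in\Gamma_Sx$.
\end{proof}

\section{Non-reducibility among the relations}\label{S:3}

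\subsection{Reductions and inclusions}

Let $\partial F$ be the space of infinite reduced words, and let $\overline F=F\cup\partial F$ be the usual compactification. The points of $F$ are isolated in it, and words with a long common initial segment are close. The group $F$ acts on $\overline F$ on the left by homeomorphisms. We need two elementary facts. First, for $\varphi\in C(\overline F)$ and $u,v\in F$,
\begin{equation}\label{E:small}
\varphi(uwv)-\varphi(uw)\to0\ \hbox{ as }|w|\to\infty.
\end{equation}
Second, for $\omega\in\partial F$, let $m_N(\omega)$ be the uniform probability measure on the initial segments of $\omega$ of lengths $1,\dots,N$. Then
\begin{equation}\label{E:ray}
\|m_N(u\omega)-u\,m_N(\omega)\|\leq2|u|/N.
\end{equation}
This holds because the two measures live on the rays from $1$ and from $u$ to $u\omega$, and their supports share at least $N-|u|$ points.

\begin{theorem}\label{T:rig}
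Let $S$ and $T$ be sets of primes, and let $X\subseteq X_S$ be an invariant conull Borel set. If the restriction of $Q_S$ to $X$ is Borel reducible to $Q_T$, then $S\subseteq T$.
\end{theorem}

\begin{proof}
Let $f\colon X\to X_T$ be a Borel reduction. By Lemma~\ref{L:free}, the equation
\[
f(\gamma x)=\alpha(\gamma,x)f(x)
\]
defines a Borel map $\alpha\colon\Gamma_S\times X\to\Gamma_T$. It satisfies the cocycle identity $\alpha(\gamma'\gamma,x)=\alpha(\gamma',\gamma x)\alpha(\gamma,x)$.

Suppose that $p\in S\setminus T$. Let $H_0$ and $H_1$ be the copies of $F$ at the coordinates $0$ and $1$ of $F^{\Z/p}\subseteq\Delta_S$, and let $\sigma\in W_p$ be the rotation by $1$. The groups $H_0$ and $H_1$ commute with each other, they are normal in $\Delta_S$, and $\sigma H_0\sigma^{-1}=H_1$. We will reach a contradiction by showing that $H_0$ is amenable.

For the three claims below, fix $q\in T$. Write the $q$-th coordinate of $\alpha(\gamma,x)$ as
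\[
\alpha_q(\gamma,x)=\big(u(\gamma,x),r(\gamma,x)\big)\in W_q.
\]
Let $Y=X\times\Z/q$, and let $\kappa$ be the product of $\mu_S$ and the uniform probability measure. Put
\[
\gamma(x,k)=\big(\gamma x,\,k+r(\gamma,x)\big),\qquad\beta\big(\gamma,(x,k)\big)=u(\gamma,x)_{k+r(\gamma,x)}.
\]
By the multiplication rule in $W_q$, the first formula defines a $\kappa$-preserving action of $\Gamma_S$ on $Y$, and $\beta\colon\Gamma_S\times Y\to F$ satisfies the cocycle identity. Subsets of $Y$ and functions on $Y$ are considered modulo null sets.

\begin{claim}\label{Cl:inv}
Each $\Delta_S$-invariant measurable subset of $Y$ is $\sigma$-invariant.
\end{claim}

\noindent{\em Proof of Claim~\ref{Cl:inv}.}
The action on $Y$ commutes with the translations of $\Z/q$. So the space of $\Delta_S$-invariant functions in $L^2(Y)$ is spanned by its non-zero elements of the form
\[
\xi(x,k)=\eta(x)\chi(k),
\]
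with $\chi$ a character of $\Z/q$. It is enough to show that $\xi\circ\sigma=\xi$ for such $\xi$.

The function $\xi^q$ is $\Delta_S$-invariant and depends only on $x$. By ergodicity of $\Delta_S$ on $X$, it is a non-zero constant. Since $\sigma$ normalizes $\Delta_S$, the function $(\xi\circ\sigma)/\xi$ is $\Delta_S$-invariant as well. It also depends only on $x$, so it is a constant $c$. We have $c^q=1$ because $\xi^q$ is constant, and $c^p=1$ because $\sigma^p=1$. As $p\neq q$, we get $c=1$, which proves the claim.

\begin{claim}\label{Cl:bd}
There is a measurable map $\nu$ from $Y$ to the probability measures on $\partial F$ such that $\nu(hy)=\beta(h,y)\nu(y)$ for all $h\in H_0$ and almost all $y$.
\end{claim}

\noindent{\em Proof of Claim~\ref{Cl:bd}.}
For a subgroup $H$ of $\Gamma_S$, an $H$-field is a measurable map $\nu$ from $Y$ to the non-negative measures on $\partial F$ of mass at most $1$ such that $\nu(hy)=\beta(h,y)\nu(y)$ for all $h\in H$ and almost all $y$. Its support is the $H$-invariant set $\{y\mid\nu(y)\neq0\}$. Countable convex combinations of $H$-fields are $H$-fields. So there is a largest support of an $H$-field, which we denote by $Y_H$.

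If $\nu$ is an $H$-field and $\gamma\in\Gamma_S$, then, by the cocycle identity, the formula $\nu'(\gamma y)=\beta(\gamma,y)\nu(y)$ defines a $\gamma H\gamma^{-1}$-field. Therefore,
\[
Y_{\gamma H\gamma^{-1}}=\gamma Y_H.
\]
It follows that $Y_{H_0}$ is $\Delta_S$-invariant. By Claim~\ref{Cl:inv}, $Y_{H_1}=\sigma Y_{H_0}=Y_{H_0}$.

Let $Z=Y\setminus Y_{H_0}$. If $Z$ is null, we obtain the claim by normalizing an $H_0$-field with full support. So assume that $\epsilon=\kappa(Z)/2>0$. The set $Z$ is invariant under $H_0$ and $H_1$. We get a contradiction by finding a non-zero $H_1$-field or a non-zero $H_0$-field with support in $Z$.

\smallskip
\noindent{\em Case 1. There is $n$ such that $\kappa(\{y\in Z\mid|\beta(h,y)|<n\})\geq\epsilon$ for all $h\in H_1$.}

The group $H_1$ acts on $Z\times F$ by $h(y,w)=(hy,\beta(h,y)w)$, preserving the product of $\kappa$ and the counting measure. In $L^2(Z\times F)$, consider the closed convex hull of the orbit of the indicator function of $Z\times\{1\}$. Each of its elements $\xi$ satisfies
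\[
\xi\geq0,\qquad\sum_w\xi(y,w)\leq1,\qquad\int_Z\sum_{|w|<n}\xi(y,w)\,d\kappa(y)\geq\epsilon.
\]
Its unique element $\xi$ of least norm is thus non-zero and $H_1$-invariant. Fix $\omega\in\partial F$. Then $\nu(y)=\sum_w\xi(y,w)\delta_{w\omega}$, extended by $0$ outside $Z$, is a non-zero $H_1$-field.

\smallskip
\noindent{\em Case 2. Case 1 fails.}

For each $n\in\N$, there is $h_n\in H_1$ with $\kappa(\{y\in Z\mid|\beta(h_n,y)|\geq n\})\geq\epsilon$. For $y\in Z$, put
\[
w_n(y)=\beta(h_n,y)^{-1},\qquad\nu_n(y)=c_n(w_n(y))\,\delta_{w_n(y)},
\]
where $c_n(w)=\min(1,|w|/n)$. We pass to a subsequence along which $\nu_n$ converges weak$^*$ in the dual of $L^1(Z;C(\overline F))$. The limit is a measurable map $\nu$ from $Z$ to the non-negative measures on $\overline F$ of mass at most $1$. The integral of the mass of $\nu(y)$ is at least $\epsilon$. Each $w\in F$ is isolated in $\overline F$ and $c_n(w)\to0$, so $\nu(y)$ is concentrated on $\partial F$ for almost all $y$.

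Let $h\in H_0$. Since $hh_n=h_nh$, the cocycle identity gives
\begin{equation}\label{E:comm}
w_n(hy)=\beta(h,y)\,w_n(y)\,\beta(h,h_ny)^{-1}.
\end{equation}
For fixed $u,v\in F$ and $\varphi\in C(\overline F)$, we have
\begin{equation}\label{E:unif}
\sup_{w\in F}\big|c_n(uwv)\varphi(uwv)-c_n(w)\varphi(uw)\big|\to0\ \hbox{ as }n\to\infty.
\end{equation}
Indeed, $|c_n(uwv)-c_n(w)|\leq(|u|+|v|)/n$; for $|w|\leq\sqrt n$, we have $c_n(w)\leq1/\sqrt n$; and for $|w|>\sqrt n$, we use \eqref{E:small}.

The distribution of $\beta(h,h_ny)$ does not depend on $n$, as $h_n$ preserves $\kappa$. So, outside a set of arbitrarily small measure, the two outer factors in \eqref{E:comm} range over a finite set independent of $n$. Now \eqref{E:comm} and \eqref{E:unif} show that
\[
\int_Z\big|\langle\nu_n(hy),\varphi\rangle-\langle\beta(h,y)\nu_n(y),\varphi\rangle\big|\,d\kappa(y)\to0.
\]
Passing to the weak$^*$ limit on each of the sets $\{y\in Z\mid\beta(h,y)=u\}$, we get $\nu(hy)=\beta(h,y)\nu(y)$ almost everywhere on $Z$. Thus $\nu$, extended by $0$, is a non-zero $H_0$-field. The claim is proved.

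\begin{claim}\label{Cl:app}
There are measurable maps $M_N^q$, for $N\in\N$, from $X$ to the probability measures on $W_q$ such that, for all $h\in H_0$ and almost all $x$,
\[
\|M_N^q(hx)-\alpha_q(h,x)M_N^q(x)\|\to0\ \hbox{ as }N\to\infty.
\]
\end{claim}

\noindent{\em Proof of Claim~\ref{Cl:app}.}
With $\nu$ from Claim~\ref{Cl:bd}, let $\overline m_N(y)$ be the average of $m_N(\omega)$ with respect to $\nu(y)$. By \eqref{E:ray},
\[
\|\overline m_N(hy)-\beta(h,y)\overline m_N(y)\|\leq2|\beta(h,y)|/N.
\]
Let $M_N^q(x)$ be the distribution of $(v,s)\in W_q$, where the coordinates $v_k$ and $s$ are independent, $v_k$ has distribution $\overline m_N(x,k)$, and $s$ is uniform.

Write $\alpha_q(h,x)=(u,r)$. The coordinates of $(u,r)(v,s)$ are again independent, and the last one is uniform. The coordinate with index $k+r$ is $u_{k+r}v_k$. Since $u_{k+r}=\beta(h,(x,k))$, its distribution is within $2|u_{k+r}|/N$ of $\overline m_N(hx,k+r)$. So the norm in the claim is at most $2\sum_k|u_k|/N$, as needed.

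\smallskip

We can now finish the proof of the theorem. Let $\delta>0$. Choose a finite set $T_0\subseteq T$ such that, for each of the two free generators $h$ of $H_0$, we have $\alpha(h,x)\in\Gamma_{T_0}$ outside a set of measure $\delta$. Let $M(x)$ be the product of the measures $M_N^q(x)$ over $q\in T_0$, viewed as a measure on $\Gamma_T$. By Claim~\ref{Cl:app} and bounded convergence, for large $N$ and both generators $h$,
\begin{equation}\label{E:reit}
\int_X\|M(hx)-\alpha(h,x)M(x)\|\,d\mu_S(x)\leq3\delta.
\end{equation}
Let $\Gamma_S$ act on $X\times\Gamma_T$ by
\[
\gamma(x,\lambda)=(\gamma x,\alpha(\gamma,x)\lambda).
\]
Let $\tau$ be the probability measure on $X\times\Gamma_T$ with marginal $\mu_S$ and conditional measures $M(x)$. Then \eqref{E:reit} says that $\|h\tau-\tau\|\leq3\delta$.

This action is free. Its orbits are exactly the non-empty fibers of the Borel map $(x,\lambda)\mapsto\lambda^{-1}f(x)$. Indeed, the map is invariant. Conversely, if $\lambda^{-1}f(x)=(\lambda')^{-1}f(x')$, then $x'=\gamma x$ for some $\gamma$, because $f$ is a reduction, and $\alpha(\gamma,x)\lambda=\lambda'$, because $\Gamma_T$ acts freely on $X_T$.

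By the Lusin--Novikov theorem \cite[Theorem~18.10]{Ke}, some Borel set meets each of these countable fibers in exactly one point. So there is a Borel $\Gamma_S$-equivariant map $X\times\Gamma_T\to\Gamma_S$. A choice of coset representatives gives an $H_0$-equivariant map $\Gamma_S\to H_0$. The image of $\tau$ under the composition is a probability measure on $H_0$ that each generator moves by at most $3\delta$ in norm. Since $\delta$ was arbitrary, $H_0$ is amenable by Reiter's criterion. This is impossible, as $H_0$ is isomorphic to $F$.
\end{proof}

\subsection{A countable relation that is not below $E_2$}

The following observation, which may be known, is not needed for Theorem~\ref{T:main}. It shows that Theorem~\ref{T:one} does not extend to all free actions of $F$, and that the universal countable Borel equivalence relation is not Borel reducible to $E_2$.

\begin{proposition}\label{P:shift}
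The orbit equivalence relation of the free part of the shift action of $F$ on $2^F$ is not Borel reducible to $E_2$.
\end{proposition}

\begin{proof}
Let $m$ be the uniform product measure on $2^F$. The free part is conull. The representation of $F$ on the functions in $L^2(m)$ with mean zero is a multiple of the regular representation, so it has no almost invariant vectors. Applying this to the centered indicator functions of the level sets of a test $g$, we find a constant $c$, independent of $g$, with
\[
(m\times m)\big(\{(x,y)\mid g(x)\neq g(y)\}\big)\leq c\sum_{s\in\{a,b\}}m\big(\{x\mid g(x)\neq g(sx)\}\big).
\]

Suppose that $\theta$ is a Borel reduction to $E_2$. Let $\rho_{k,l}(x,y)$ be the sum of $1/n$ over all $n\in\theta(x)\sd\theta(y)$ with $k\leq n\leq l$. Choose a random set $A\subseteq[k,l]$, including each $n$ independently with probability $1-e^{-1/n}$. Averaging the inequality above for $g(x)=\theta(x)\cap A$, we get
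\[
\iint\big(1-e^{-\rho_{k,l}(x,y)}\big)\,dm(x)\,dm(y)\leq c\sum_{s\in\{a,b\}}\int\big(1-e^{-\rho_{k,l}(x,sx)}\big)\,dm(x).
\]
Let $l\to\infty$ and then $k\to\infty$. The right-hand side tends to $0$, since $\theta(x)E_2\theta(sx)$. The left-hand side tends to $1$, since almost every pair $(x,y)$ lies in distinct orbits. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:4}

Let $p_1,p_2,\dots$ list the primes. For $z\in2^\N$, let
\[
S(z)=\{p_{2k-z(k)}\mid k\in\N\}.
\]
The map $z\mapsto S(z)$ is continuous. Each $S(z)$ contains exactly one of $p_{2k-1}$ and $p_{2k}$ for each $k$, so
\begin{equation}\label{E:anti}
S(z)\subseteq S(z')\Rightarrow z=z'.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:main}]
For a non-empty Borel set $U\subseteq2^\N$, let $R_U$ be the restriction of $Q$ to the Borel set
\[
\{(S(z),x)\mid z\in U\hbox{ and }x\in X_{S(z)}\}.
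\]
This is a countable Borel equivalence relation, and (ii) is witnessed by the inclusion map.

By Theorem~\ref{T:con}, $R_U\leB E_2$. For $z\in U$, the relation $Q_{S(z)}$ has the non-atomic ergodic probability measure $\mu_{S(z)}$, so it is not smooth. Hence $E_0\leB Q_{S(z)}\leB R_U$ by \cite{HKL}, and (i) holds.

To prove (iii), let $f$ be a Borel reduction of $R_U$ to $R_V$, and let $z\in U$. The first coordinate of $f(S(z),x)$ is a $\Gamma_{S(z)}$-invariant Borel function of $x\in X_{S(z)}$. By ergodicity, there is $z'\in V$ such that this coordinate equals $S(z')$ on an invariant conull Borel set $X$. On $X$, the second coordinate of $f(S(z),x)$ is a Borel reduction of $Q_{S(z)}$ to $Q_{S(z')}$. Theorem~\ref{T:rig} gives $S(z)\subseteq S(z')$, so $z=z'\in V$ by \eqref{E:anti}. Thus $U\subseteq V$.
\end{proof}

\end{document}
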